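# Quasi-isometric rigidity of complex nilpotent Lie groups and of nilpotent groups with rigid cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that quasi-isometric simply connected nilpotent Lie groups are isomorphic. We prove this whenever one of the two groups is a complex Lie group. We also prove it for a large class of real groups, including the unitriangular groups and groups of arbitrarily large class with a generic first relation. For lattices in all these groups we obtain the quasi-isometry classification and the bi-Lipschitz classification, and we answer Dymarz's question on $m$-to-one self quasi-isometries.

## 1. Introduction

All Lie groups below are connected, simply connected and nilpotent. They carry left-invariant Riemannian metrics unless stated otherwise, and $|x|=d(1,x)$. We write $\gamma_j$ for the terms of the lower central series. The Carnot group $\operatorname{gr}N$ has Lie algebra $\bigoplus_j\gamma_j\mathfrak n/\gamma_{j+1}\mathfrak n$ and carries a Carnot–Carathéodory metric.

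Dymarz [D1] studied when quasi-isometric amenable groups are bi-Lipschitz equivalent, and asked which amenable groups have $m$-to-one self quasi-isometries. The two equivalence relations differ for lamplighter groups [D2]. Burago [Bu] recently showed that they differ for lattices in one eight-dimensional nilpotent group. For nilpotent groups in general, neither classification is known. The central problem is the following; see [FM, Co].

**Conjecture.** Quasi-isometric simply connected nilpotent Lie groups are isomorphic.

### Previous results

Pansu [P1, P2] proved that $\operatorname{gr}N$ is the asymptotic cone of $N$ and is a quasi-isometry invariant. This settles the conjecture in class at most two. Shalom [Sh] and Sauer [Sa] proved the invariance of the Betti numbers and of the real cohomology ring for finitely generated nilpotent groups. For Lie groups see [GK, AY]. Dehn functions separate further examples [LPT], and [MST, Bu] relate the maps induced on the cone and on cohomology.

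These invariants settle particular cases [Am, GK]. But the cone and the cohomology ring together fail to determine the group already in dimension six (Example 6.3).

The preprint arXiv:2611.12009 announces the whole conjecture as a consequence of the assertion that integrable measure equivalence determines the Mal'cev completion. That assertion contradicts [DLT], where nilpotent groups with the same cone are shown to be integrably measure equivalent. We therefore regard the conjecture as open.

### New results

**Theorem A.** *Let $N$ be a complex nilpotent Lie group, $H$ a real nilpotent Lie group, and $f:H\to N$ a quasi-isometry. Then there is an isomorphism of real Lie groups $\Phi:H\to N$. It can be chosen so that, for every $\varepsilon>0$,*
$$d\big(f(x),\,\Phi(x)Z(N)\big)=O(|x|^\varepsilon)\qquad(|x|\to\infty).$$

There is no restriction on dimension, class or cone. The centre $Z(N)$ cannot be omitted, because of central shears.

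**Theorem B.** *Let $N$ be a real nilpotent Lie group with $\operatorname{gr}\mathfrak n=\bigoplus V_j$, and let $k\ge1$ be such that $\gamma_{k+1}N$ is abelian. Assume:*

- **(R)** *for $1\le j\le k$ and $0\ne a\in V_j\otimes\mathbb C$, the map $\operatorname{ad}a$ has rank at least $2$ on $\operatorname{gr}\mathfrak n\otimes\mathbb C$;*
- **(L)** *every bi-Lipschitz self-homeomorphism of $\operatorname{gr}N$ is a graded automorphism followed by a translation.*

*Then the conclusion of Theorem A holds for every quasi-isometry $f:H\to N$, with $\gamma_{k+1}N$ in place of $Z(N)$.*

For $j=1$, condition (R) says that $\operatorname{gr}N$ is a *rigid* Carnot group, meaning that its smooth contact maps form a finite-dimensional family [OW, DR]. For metabelian $N$, and in particular in class three, this is all that (R) requires.

Smooth global quasiconformal maps of rigid Carnot groups are affine [CO]. So (L) follows from (R) whenever bi-Lipschitz maps of the cone are smooth. The Regularity Conjecture [KMX1] predicts that they always are. This is known when the graded automorphisms act conformally on $V_1$ [CC], and for the unitriangular groups $UT_d(\mathbb R)$ with $d\ge4$ [KMX2]. Section 6 gives unconditional applications.

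**Corollary C.** *Let $N$ be as in Theorem A or B, let $\Gamma<N$ be a nontrivial lattice, and let $\Lambda$ be a finitely generated torsion-free nilpotent group.*

1. *$\Lambda$ is quasi-isometric to $\Gamma$ if and only if it is isomorphic to a lattice in $N$.*
2. *$\Lambda$ is bi-Lipschitz equivalent to $\Gamma$ if and only if it is isomorphic to a lattice in $N$ with the same covolume as $\Gamma$.*
3. *For each $m\ge2$, the group $\Gamma$ has an $m$-to-one self quasi-isometry if and only if the real Lie algebra $\mathfrak n$ has a derivation of nonzero trace.*

We do not prove the conjecture for all real groups.

### Method

We construct the isomorphism from $f$ by straightening $f$ modulo smaller and smaller ideals, allowing errors of subpolynomial size. If one step fails, a blow-up produces a non-affine solution, of subquadratic growth, of a linear system of differential equations. A Liouville theorem excludes it. Once the remaining ideal is abelian, averaging finishes the proof. The blow-up is modelled on scaling proofs of Schauder estimates [Si].

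## 2. Tame maps

### 2.1 Definitions

Elements of a Lie algebra act on functions as left-invariant vector fields. Let $\mathcal A$ be the algebra of smooth functions $u$ on $H$ such that
$$|Pu(x)|\le C_{P,\varepsilon}(1+|x|)^\varepsilon$$
for every $\varepsilon>0$ and every left-invariant differential operator $P$, including $P=1$. We use the same symbol for vector-valued functions.

A smooth map $f:H\to N$ is *tame* if $\omega=f^{-1}df$ satisfies $\omega(X)\in\mathcal A$ for all $X\in\mathfrak h$. The form $\omega$ satisfies the Maurer–Cartan equation
$$[\omega(X),\omega(Y)]-\omega([X,Y])=Y\omega(X)-X\omega(Y).\tag{2.1}$$

A *modification* of $f$ is a map $f\exp u$, where $u\in\mathcal A$ is $\mathfrak n$-valued. The group law is polynomial, so modifications of tame maps are tame, and a modification of a modification is again a modification.

We call $f$ *straight modulo an ideal* $\mathfrak m$ if $\omega$ is constant modulo $\mathfrak m$. By (2.1) this constant is a homomorphism $\mathfrak h\to\mathfrak n/\mathfrak m$. Modulo $\exp\mathfrak m$, the map $f$ is then a left translate of the corresponding group homomorphism.

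**Lemma 2.1.** *Every quasi-isometry $f:H\to N$ is at bounded distance from a smooth map $f_0$ for which $\omega$ and each of its left-invariant derivatives is bounded.*

*Proof.* We use the centre of mass of Buser and Karcher [BK]. Given finitely many points $y_\lambda\in N$ and weights $t_\lambda$ of sum $1$, there is a unique $c\in N$ with $\sum t_\lambda\log(c^{-1}y_\lambda)=0$. Indeed, solve the equation modulo the centre by induction, and note that replacing $c$ by $c\exp z$, with $z$ central, changes the sum by $-z$. The solution is polynomial in the data and equivariant under left translations.

Take a separated net in $H$ and a partition of unity $(\chi_\lambda)$ indexed by it, supported in balls of fixed radius and with uniformly bounded derivatives. Let $f_0(x)$ be the centre of mass of the points $f(\lambda)$ with weights $\chi_\lambda(x)$. Near any $x$, boundedly many points contribute, and they lie at bounded distance from $f(x)$. Equivariance gives the bounds. ∎

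From now on, $f$ denotes a modification of such a map $f_0$.

### 2.2 The free cover and blow-downs

Let $F$ be a free nilpotent Lie group on $\dim\mathfrak h/[\mathfrak h,\mathfrak h]$ generators, of class at least those of $H$ and $N$. It is a Carnot group, with first layer $\mathfrak f_1$ and dilations $\delta_r$, and we give it a Carnot–Carathéodory metric.

Fix a surjection $\pi:F\to H$. It is Lipschitz, and every $x\in H$ has a lift of norm $O(1+|x|)$. It induces a graded surjection $F\to\operatorname{gr}H$, which identifies the first layers. We regard functions on $H$ and on $\operatorname{gr}H$ as functions on $F$.

A vector-valued function on any of these groups is *affine* if it is a constant plus a homomorphism. A polynomial on $F$ of growth $o(|y|^2)$ is affine, as one sees by splitting it into homogeneous parts.

A *window* is a sequence $(x_n,r_n)$ with $x_n\in F$, $r_n\to\infty$ and $|x_n|\le r_n^C$ for some $C$. We write $r=r_n$ and pass to subsequences without comment. For fixed $K$, each function in $\mathcal A$ is $O(r^\varepsilon)$ on $B(x_n,Kr)$. Estimates involving $\varepsilon$ hold for every $\varepsilon>0$.

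We use Pansu's theorems [P1, P2] in the following form. After recentring at $x_n$ and rescaling by $r$, the quasi-isometry $f_0$ subconverges to a bi-Lipschitz homeomorphism $f_\infty:\operatorname{gr}H\to\operatorname{gr}N$, called a *blow-down*. This map is Pansu differentiable almost everywhere, and its differentials are graded isomorphisms. In particular, $\dim H=\dim N$.

Put $V=\mathfrak n/[\mathfrak n,\mathfrak n]$, and let $f^{ab}$ and $f^{ab}_\infty$ be the projections of $f$ and $f_\infty$ to $V$. Along a window the modification is negligible, so
$$r^{-1}\big(f^{ab}(x_n\delta_ry)-f^{ab}(x_n)\big)\longrightarrow f_\infty^{ab}(y)\tag{2.2}$$
locally uniformly on $F$.

We write $A(y):\mathfrak f_1\to V$ for the first layer of the differential of $f_\infty$ at $y$, and call any such map a *slope*. Slopes are invertible. By (2.2), if $f$ is straight modulo $\mathfrak m$, then every slope agrees with $\omega\circ\pi$ modulo the image of $\mathfrak m$ in $V$.

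### 2.3 Abelian ideals

**Lemma 2.2.** *If a tame map is straight modulo an abelian ideal $\mathfrak m$, then the resulting homomorphism $\mathfrak h\to\mathfrak n/\mathfrak m$ lifts to a homomorphism $\mathfrak h\to\mathfrak n$.*

*Proof.* Let $\mathcal L$ be the affine space of linear lifts. For $\psi\in\mathcal L$ put
$$\kappa(\psi)(X,Y)=[\psi X,\psi Y]-\psi[X,Y].$$
Since $\mathfrak m$ is abelian, $\kappa$ is an affine map, so its image is closed.

Choose $\chi\in C_c^\infty(F)$ of integral $1$, and put $\langle u\rangle_r=\int u(\delta_ry)\chi(y)\,dy$. For $u\in\mathcal A$ and $X\in\mathfrak h$, integration by parts gives $\langle Xu\rangle_r=O(r^{\varepsilon-1})$. Now $\langle\omega\rangle_r\in\mathcal L$, and (2.1) gives
$$\kappa(\langle\omega\rangle_r)=\langle \kappa(\omega)\rangle_r\longrightarrow0.$$
Hence $\kappa$ has a zero. ∎

**Lemma 2.3.** *Suppose that $f$ is straight modulo an abelian ideal $\mathfrak m$ which is central or is contained in $[\mathfrak n,\mathfrak n]$. Then there is an isomorphism $\Phi:H\to N$ with $d(f_0(x),\Phi(x)\exp\mathfrak m)=O(|x|^\varepsilon)$. Moreover, $\operatorname{gr}\Phi$ is a differential of a blow-down.*

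*Proof.* Take the lift given by Lemma 2.2 and any slope $A$. The lift induces $A$ on abelianizations, modulo the image of $\mathfrak m$. If $\mathfrak m\subset[\mathfrak n,\mathfrak n]$, it induces $A$ exactly. If $\mathfrak m$ is central, we arrange this by adding a linear map $\mathfrak h/[\mathfrak h,\mathfrak h]\to\mathfrak m$.

The lift is then onto, and so it is an isomorphism by dimension. The corresponding group isomorphism $\Phi$ satisfies $f=f(1)\Phi$ modulo $\exp\mathfrak m$. Conjugating $\Phi$ by $f(1)$ gives the distance estimate and does not change $\operatorname{gr}\Phi$. ∎

## 3. The blow-up

**Lemma 3.1.** *Let $b$ be a smooth vector-valued function on $H$ with $Xb\in\mathcal A$ for all $X\in\mathfrak h$. Suppose that $b$ is not the sum of an affine function and a function in $\mathcal A$. Then there are $\theta\in(0,\frac14)$, a window, affine functions $\ell_n$ and numbers $E=E_n$ such that*
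$$r^\theta\le E=O(r^{1+\varepsilon}),\qquad d\ell_n=O(r^\varepsilon),$$
*and the functions*
$$U_n(y)=E^{-1}(b-\ell_n)(x_n\delta_ry)$$
*converge locally uniformly to a continuous function $U$. The limit factors through $\operatorname{gr}H$, satisfies $|U(y)|\le C(1+|y|)^{1+\theta}$, and is not a polynomial.*

*Proof.* For $x\in F$ and $r\ge1$, let
$$D(x,r)=\min_{\ell\text{ affine}}\ \sup_{B(x,r)}|b-\ell|.$$
The hypothesis gives
$$D(x,r)\le C_\varepsilon\, r(r+|x|)^\varepsilon.\tag{3.1}$$
We use repeatedly that if two affine functions differ by at most $\eta$ on a ball of radius $t$, then their differentials differ by $O(\eta/t)$.

Suppose that $D(1,r)=O(r^{2\theta})$ for all $\theta\in(0,\frac14)$. Then the differentials of the best approximations on the balls $B(1,2^j)$ converge at rate $O(2^{j(2\theta-1)})$. The limiting homomorphism $\ell$ satisfies $b-\ell=O((1+|x|)^{2\theta})$ for all such $\theta$. So $b-\ell\in\mathcal A$, contrary to the hypothesis. We can therefore fix $\theta$ for which $D(1,r)/r^{2\theta}$ is unbounded.

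Put
$$w_n(x,r)=(r+|x|)^\theta(r^\theta+r/n),\qquad S_n=\sup_{x,\ r\ge1}\frac{D(x,r)}{w_n(x,r)}.$$
Each $S_n$ is finite by (3.1), and $S_n\to\infty$. Choose $(x_n,r_n)$ at which the ratio is at least $S_n/2$. Let $E=D(x_n,r_n)$, and let $\ell_n$ be a best approximation on that ball.

By (3.1), $S_n=O(r^{1-\theta})$, so $r\to\infty$. For large $n$,
$$(r+|x_n|)^\theta\le E\le Cr(r+|x_n|)^{\theta/2}.$$
Hence $(x_n,r_n)$ is a window. The bounds on $E$ and $d\ell_n$ follow, since $b$ has oscillation $O(r^{1+\varepsilon})$ on $B(x_n,r)$.

For $t\ge1/r$, our choice implies that $U_n$ is within
$$2(1+t+|y|)^\theta\max(t^\theta,t)$$
of an affine function on $B(y,t)$. On $B(1,1)$, the zero function is a best approximation, with error $1$.

Comparing approximations on the balls $B(1,2^j)$ gives $|U_n(y)|\le C(1+|y|)^{1+\theta}$. Now let $y$ lie in a compact set, and compare approximations on the balls $B(y,2^{-j})$. For $1/r\le t\le1$, the approximation on $B(y,t)$ has differential $O(t^{\theta-1})$. So $U_n$ has oscillation $O(t^\theta)$ on that ball.

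By the Arzelà–Ascoli argument, a subsequence converges locally uniformly to a continuous $U$. On $B(1,1)$ it has distance $1$ from the affine functions. Since its growth is subquadratic, it is not a polynomial.

Finally, let $X$ be a homogeneous element of the kernel of $\mathfrak f\to\operatorname{gr}\mathfrak h$. It is the lowest-degree term of an element of $\ker\pi$. Rescaling that element gives $X_n\to X$ with $X_nU_n=0$. Thus $XU=0$, and $U$ factors through $\operatorname{gr}H$. ∎

### The inductive step

The following set-up is used for both theorems. Suppose that $f$ is straight modulo $\mathfrak m$, and let $\mathfrak m'$ be a subspace with
$$[\mathfrak n,\mathfrak m]\subset\mathfrak m'\subset\mathfrak m.$$
Then $\mathfrak m'$ is an ideal, and $\mathfrak m/\mathfrak m'$ is central in $\mathfrak n/\mathfrak m'$. Lemma 2.2, applied in this quotient, gives a homomorphism $\bar\varphi:\mathfrak h\to\mathfrak n/\mathfrak m'$ and a function $b:H\to\mathfrak m/\mathfrak m'$ with
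$$f=f(1)\,\bar\Phi\,\exp b\pmod{\exp\mathfrak m'},\qquad db=\omega-\bar\varphi.\tag{3.2}$$
Capital letters denote the corresponding group homomorphisms.

If $b=\ell+u$ with $\ell$ affine and $u\in\mathcal A$, then modifying $f$ by a lift of $-u$ makes it straight modulo $\mathfrak m'$. Otherwise Lemma 3.1 applies. So **to straighten $f$ modulo $\mathfrak m'$, it suffices to show that the resulting limit $U$ would be a polynomial.**

Fix a linear section of $\mathfrak n\to\mathfrak n/\mathfrak m'$ and use it to lift $\bar\varphi\pi+d\ell_n$ on $\mathfrak f_1$. By freeness the lift extends to a homomorphism $\varphi_n:\mathfrak f\to\mathfrak n$. Define $v=v_n$ and $e=e_n$ on $F$ by
$$f(x_ny)=f(x_n)\Phi_n(y)\exp v(y),\qquad e(X)(y)=\omega(\pi X)(x_ny)-\varphi_nX.$$
After subtracting a constant from $U$, we have the following facts.

**(a)** Both $v$ and $e$ take values in $\mathfrak m$, and $v(1)=0$. On $B(1,Kr)$ we have $\varphi_n,\ e=O(r^\varepsilon)$.

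**(b)** Modulo $\mathfrak m'$ we have $v(y)=(b-\ell_n)(x_ny)-(b-\ell_n)(x_n)$. Hence $E^{-1}v\circ\delta_r\to U$ modulo $\mathfrak m'$.

**(c)** Let $\beta(z)=z/(1-\exp(-z))=1+z/2+\cdots$. For all $X\in\mathfrak f$,
$$Xv+[\varphi_nX,v]=\beta(\operatorname{ad}v)\,e(X).\tag{3.3}$$
This is a rearrangement of $\omega(\pi X)=\exp(-\operatorname{ad}v)\varphi_nX+\beta(\operatorname{ad}v)^{-1}Xv$.

**(d)** Suppose that $db$ is bounded and that $b_\infty(y)=\lim r^{-1}(b(x_n\delta_ry)-b(x_n))$ is affine. Then $E=o(r)$ and $d\ell_n\to db_\infty$. For $X\in\mathfrak f_1$, the functions $e(X)\circ\delta_r$, taken modulo $\mathfrak m'$, are bounded and tend to $0$ weak-$*$. Indeed, they are the $X$-derivatives of $(E/r)U_n$, which tends to $0$ locally uniformly.

## 4. Complex groups

In this section $\mathfrak n$ is a complex Lie algebra. Then $\mathfrak g=\operatorname{gr}\mathfrak n$ is complex as well. Let $\mathfrak a\subset V$ consist of the first-layer elements that are central in $\mathfrak g$.

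We extend real-linear maps into complex vector spaces complex-linearly to the complexification of their domain. In particular, (3.3) holds for $X\in\mathfrak f\otimes\mathbb C$.

A slope $A_0$ identifies $\operatorname{gr}H$ with the complex group $\operatorname{gr}N$. The space
$$T^{0,1}=\ker(A_0:\mathfrak f_1\otimes\mathbb C\to V)$$
generates the Lie algebra of antiholomorphic left-invariant fields. Its conjugate $T^{1,0}$ is mapped isomorphically onto $V$, and commutes with $T^{0,1}$ in $\operatorname{gr}\mathfrak h\otimes\mathbb C$.

**Lemma 4.1.** *Let $U$ be a continuous function of polynomial growth on $\operatorname{gr}H$, with values in a complex vector space. If $XU$ is a constant distribution for every $X\in T^{0,1}$, then $U$ is a polynomial.*

*Proof.* Subtract a homomorphism with the same derivatives along $T^{0,1}$. The difference is killed by all antiholomorphic left-invariant fields. In exponential coordinates it is an entire function of polynomial growth. ∎

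### 4.1 Bi-Lipschitz maps of the cone

We use the following case of the pullback theorem of Kleiner, Müller and Xie [KMX1].

> Let $G$ be a Carnot group of homogeneous dimension $\nu$, and let $g:G\to G$ be Lipschitz. Let $\sigma,\zeta$ be closed left-invariant forms, homogeneous under the dilations. Suppose that their degrees add up to $\dim G-1$ and their weights add up to $\nu-1$. Then $\int g_P^*\sigma\wedge d\chi\wedge\zeta=0$ for all $\chi\in C_c^\infty(G)$.

Here a form has weight $w$ if $\delta_r^*$ multiplies it by $r^w$, and $g_P^*$ is pullback by the Pansu differential. The next proof follows the strategy used in [KMX1] for complexified Carnot groups.

**Proposition 4.2.** *The horizontal differential of a bi-Lipschitz homeomorphism $g$ of $\operatorname{gr}N$ is almost everywhere constant modulo $\mathfrak a$.*

*Proof.* Write $\mathfrak g=\mathfrak g'\oplus\mathfrak a$ as complex graded Lie algebras. We may assume that $q=\dim_{\mathbb C}\mathfrak g'>0$. Let $V'$ be the first layer of $\mathfrak g'$ and $J$ its complex structure. No nonzero element of $V'$ commutes with all of $V'$.

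A real graded automorphism of $\mathfrak g$ preserves $\mathfrak a$, so it induces an automorphism $A$ of $\mathfrak g'=\mathfrak g/\mathfrak a$. We claim that *either $A$ is complex-linear, or its complex-linear part has complex corank at least two.*

On $V'$, the operator $J'=AJA^{-1}$ satisfies $[J'X,Y]=[X,J'Y]$. Take the component of this identity that is antilinear in $X$ and linear in $Y$. It shows that the antilinear part of $J'$ vanishes, so $J'$ commutes with $J$. Hence $V'=V_+\oplus V_-$, with $J'=\pm J$ on $V_\pm$. The same identity gives $[V_+,V_-]=0$.

If $V_-=0$, then $A$ is complex-linear on $V'$, and therefore on $\mathfrak g'$. Otherwise $\dim_{\mathbb C}V_-\ge2$, because $V_-$ is not central. The complex-linear part $\frac12(A-JAJ)$ kills $A^{-1}V_-$. This proves the claim.

Let $\sigma$ be a left-invariant holomorphic volume form on $\exp\mathfrak g'$, and let $\tau$ be a constant real volume form on $\mathfrak a$. Let $X$ be an antiholomorphic vector in $V'\otimes\mathbb C$ or a real vector in $\mathfrak a$. The form $\zeta=\iota_X(\bar\sigma\wedge\tau)$ is closed, by unimodularity. The pullback theorem applies to the real and imaginary parts of $\sigma$ and $\zeta$.

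Only the components of $g_P^*\sigma$ of types $(q,0)$ and $(q-1,1)$ contribute to $g_P^*\sigma\wedge d\chi\wedge\zeta$. By the claim, the second component vanishes. The first is $\Delta\sigma$, where $\Delta$ is a bounded function that is nonzero exactly where the induced differential on $\mathfrak g'$ is complex-linear.

We obtain $\int\Delta\,X\chi=0$ for all such $X$. So $\Delta$ is a bounded holomorphic function on $\exp\mathfrak g'\cong\mathbb C^q$, and hence is constant.

After composing $g$ with a graded automorphism, we may assume that its differential is the identity at some point of approximate continuity. Then the constant $\Delta$ is nonzero, and the induced differential is complex-linear almost everywhere. The $V'$-component of $g$ is therefore a holomorphic Lipschitz function on $\exp\mathfrak g'$. It is a polynomial of linear growth, so it is affine. ∎

### 4.2 Proof of Theorem A

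Suppose that $f$ is straight modulo a non-central complex ideal $\mathfrak m$. Put $\mathfrak k=[\mathfrak n,[\mathfrak n,\mathfrak m]]$, a proper subspace of $[\mathfrak n,\mathfrak m]$. We distinguish two cases.

- **Case I:** $[\mathfrak m,\mathfrak m]\subset\mathfrak k$. Put $\mathfrak p=\mathfrak n$.
- **Case II:** $[\mathfrak m,\mathfrak m]\not\subset\mathfrak k$. Put $\mathfrak p=\mathfrak m$.

In both cases
$$\mathfrak m'=\{a\in\mathfrak m:[\mathfrak p,a]\subset\mathfrak k\}$$
is a proper complex subspace of $\mathfrak m$ containing $[\mathfrak n,\mathfrak m]$.

We will straighten $f$ modulo $\mathfrak m'$. Starting from $\mathfrak m=\mathfrak n$ and repeating, we reach a central ideal. Lemma 2.3 then proves the theorem.

Let $W,W',W_{\mathfrak p}$ be the images of $\mathfrak m,\mathfrak m',\mathfrak p$ in $V$. The first step, with $\mathfrak m=\mathfrak n$, falls under Case II and has $W'=\mathfrak a$. So $W\subset\mathfrak a$ at every later step.

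Define the complex-bilinear map
$$Q:\mathfrak n\times\mathfrak m\to[\mathfrak n,\mathfrak m]/\mathfrak k,\qquad Q(Y,a)=[Y,a]\bmod\mathfrak k.$$
By the Jacobi identity, it depends only on $Y$ modulo $[\mathfrak n,\mathfrak n]$ and on $a$ modulo $[\mathfrak n,\mathfrak m]$. It induces a pairing on $W_{\mathfrak p}\times\mathfrak m/\mathfrak m'$ that is nondegenerate in the second variable. In Case II we have $\mathfrak m\cap[\mathfrak n,\mathfrak n]\subset\mathfrak m'$. So $\mathfrak m/\mathfrak m'=W/W'$, and $Q$ induces a nondegenerate alternating form on this space.

Define $b$ by (3.2). In Case II we may assume that $db$ is bounded. Indeed, modulo $W'$, the function $b$ differs from $f_0^{ab}$ by an affine function and a function in $\mathcal A$. Projecting $V/W'$ linearly onto $W/W'$ gives $b=b_0+u$, with $db_0$ bounded and $u\in\mathcal A$. Modifying $f$ by an $\mathfrak m$-valued lift of $-u$ replaces $b$ by $b_0$.

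Suppose that $b$ is not affine modulo $\mathcal A$, and take the data of Section 3. Let $A(y)$ be the slopes of a blow-down along the same window. Modulo $W$ they all agree with each other and with $\varphi_n$. Therefore
$$T=\{X\in\mathfrak f_1\otimes\mathbb C: A(y)X\in W_{\mathfrak p}\}$$
does not depend on $y$, and $\varphi_nX$ projects into $W_{\mathfrak p}$ for $X\in T$.

**Step 1: a compatibility condition.** Extend the quotient map $[\mathfrak n,\mathfrak m]\to[\mathfrak n,\mathfrak m]/\mathfrak k$ to a complex-linear map $p$ on $\mathfrak m$. Put $h=p(v)$. Equation (3.3) gives, for all $X\in\mathfrak f\otimes\mathbb C$,
$$Xh=-Q(\varphi_nX,v)+p\,e(X)+\tfrac12Q(v,e(X)).\tag{4.1}$$
It also gives $Xv=e(X)$ modulo $[\mathfrak n,\mathfrak m]$. So on $B(1,Kr)$ we have $v=O(r^{1+\varepsilon})$ modulo $[\mathfrak n,\mathfrak m]$, and then $h=O(r^{2+\varepsilon})$ by (4.1).

Set $h_n=(Er)^{-1}h\circ\delta_r$. Suppose that $X,Y\in\mathfrak f_1\otimes\mathbb C$ commute in $\operatorname{gr}\mathfrak h\otimes\mathbb C$, and that $Xh_n\to\xi_X$ and $Yh_n\to\xi_Y$ as distributions. We claim that
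$$X\xi_Y-Y\xi_X\ \text{ is constant.}\tag{4.2}$$

Choose $S\in\gamma_3\mathfrak f\otimes\mathbb C$ such that $\rho=[X,Y]-S$ lies in $\ker\pi\otimes\mathbb C$. Then $e(\rho)=-\varphi_n\rho$ is a constant element of $\mathfrak m\cap[\mathfrak n,\mathfrak n]$. Both $Q$-terms in (4.1) vanish for $\rho$, so $\rho h$ is constant. Hence
$$[X,Y]h_n=c_n+(r/E)\,(Sh)\circ\delta_r$$
for some constants $c_n$.

The homogeneous components of $S$ have degree at least $3$. Integrating by parts against a test function, the last term contributes
$$O\big((r/E)\,r^{-3}\,r^{2+\varepsilon}\big)=O(r^{\varepsilon-\theta})\longrightarrow0.$$
This proves (4.2). The argument works equally well with $\ell_n$ replaced by $0$ and $E$ by $r$.

**Step 2: in Case II, $b_\infty$ is affine.** If $\mathfrak m=\mathfrak n$, this is Proposition 4.2. So assume $W\subset\mathfrak a$.

Use Step 1 with $\ell_n=0$ and $E=r$. Then $\varphi_n=\varphi$ is fixed. Modulo $\mathfrak m'$, the functions $r^{-1}v\circ\delta_r$ converge locally uniformly to $b_\infty$. For $X\in\mathfrak f_1$, the bounded functions $e(X)\circ\delta_r$ converge weak-$*$ to $Xb_\infty$. So for $X\in T$, equation (4.1) gives
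$$\xi_X=-Q(\varphi X,b_\infty)+\tfrac12Q(b_\infty,Xb_\infty).$$
By (2.2), $b_\infty$ is a Lipschitz function on $\operatorname{gr}H$, and $A(y)X=\varphi X+Xb_\infty(y)$ modulo $W'$.

Let $X\in T$, and let $Y\in T\cap\mathfrak f_1$ be real. Since $A(y)Y\in\mathfrak a$, the vector $Y$ is central in $\operatorname{gr}\mathfrak h$. For commuting fields,
$$X\,Q(b_\infty,Yb_\infty)-Y\,Q(b_\infty,Xb_\infty)=2Q(Xb_\infty,Yb_\infty).$$
This is clear for smooth functions and extends to Lipschitz ones by left convolution. Therefore
$$X\xi_Y-Y\xi_X=Q(A(y)X,A(y)Y)-Q(\varphi X,\varphi Y).$$
By (4.2), the function $Q(A(y)X,A(y)Y)$ is almost everywhere constant.

Choose a point $y_0$ at which all these functions take their constant values, and put $A_0=A(y_0)$. For $X\in T^{0,1}=\ker A_0\subset T$, the constant is zero. As $Y$ varies, $A(y)Y$ ranges over $W$. So $A(y)X\in W'$ almost everywhere, and $Xb_\infty$ is constant. By Lemma 4.1, $b_\infty$ is a polynomial. It has linear growth, so it is affine.

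**Step 3: $U$ is a polynomial.** Return to the original $\ell_n$ and $E$, and fix a slope $A_0=A(y_0)$. We claim that
$$Xh_n\longrightarrow-Q(A_0X,U)\qquad(X\in T)\tag{4.3}$$
as distributions. To see this, divide (4.1) by $E$ and compose with $\delta_r$. The term $p\,e(X)/E$ tends to zero by (a).

In Case I, $Q$ vanishes on $\mathfrak m\times\mathfrak m$. So $Q(v,e(X))=0$ and $Q(\varphi_nX,v)=Q(A_0X,v)$. Now (b) gives (4.3).

In Case II, both $Q$-terms depend only on classes in $W/W'$. By Step 2 and (d), $\varphi_nX\to A_0X$ modulo $W'$. The last term is the product of a locally uniformly convergent sequence and a bounded sequence tending weak-$*$ to zero. So it tends to zero, and (b) again gives (4.3).

Take $X\in T^{0,1}$ and $Y\in T^{1,0}\cap T$. They commute in $\operatorname{gr}\mathfrak h\otimes\mathbb C$, and $A_0X=0$. By (4.2) and (4.3), $Q(A_0Y,XU)$ is constant. Since $A_0Y$ ranges over $W_{\mathfrak p}$, nondegeneracy shows that $XU$ is constant.

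By Lemma 4.1, $U$ is a polynomial. This contradicts Lemma 3.1 and proves Theorem A. ∎

## 5. Real groups

Let $s$ be the class of $N$. Choose a linear splitting $\mathfrak n=V_1\oplus\dots\oplus V_s$ of the lower central series. Subscripts denote components, and $[\ ,\ ]_0$ denotes the bracket of $\mathfrak g=\operatorname{gr}\mathfrak n$.

The next lemma is a version, for higher layers, of the rank criterion of [OW, DR].

**Lemma 5.1.** *Assume that $\operatorname{ad}a$ has rank at least $2$ on $\mathfrak g\otimes\mathbb C$ for every nonzero $a\in V_j\otimes\mathbb C$. Let $L:\mathfrak f_1\to V_1$ be invertible. If $V_i$-valued distributions $U^i$ on $F$, for $j\le i\le s$, satisfy*
$$XU^i+[LX,U^{i-1}]_0=0\qquad(X\in\mathfrak f_1,\ j<i\le s),\tag{5.1}$$
*then they are polynomials.*

*Proof.* Let $\mathcal M$ be the graded module over the enveloping algebra of $\mathfrak f\otimes\mathbb C$ generated by the spaces $V_i^*$, placed in degree $-i$ for $j\le i\le s$, with the relations
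$$X\cdot\xi+\xi\circ[LX,\,\cdot\,]_0=0\qquad(X\in\mathfrak f_1,\ \xi\in V_i^*,\ i>j).$$
A solution defines a homomorphism from $\mathcal M$ to the distributions, by $\xi\mapsto\xi(U^i)$. It suffices to show that $\dim\mathcal M<\infty$. In that case all horizontal derivatives of $U^i$ of sufficiently high order vanish, so $U^i$ is a polynomial.

First, $\mathcal M/[\mathfrak f,\mathfrak f]\mathcal M$ is a finitely generated graded module over a polynomial ring. Suppose that it is infinite-dimensional. By the Nullstellensatz, it has a one-dimensional quotient on which $\mathfrak f_1$ acts by a nonzero complex functional $\lambda$. This gives vectors $a_i\in V_i\otimes\mathbb C$, not all zero, with
$$[LX,a_i]_0=-\lambda(X)a_{i+1}\qquad(j\le i\le s,\ a_{s+1}=0).$$
Then $a_j\ne0$. The elements of $V_1$ act on the span of the $a_i$ by commuting operators, so $[\mathfrak g,\mathfrak g]$ acts trivially on it. Hence $\operatorname{ad}a_j$ has rank at most one, a contradiction.

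It remains to prove the following statement. Let $\mathfrak l$ be a finite-dimensional positively graded complex Lie algebra, and let $\mathcal M$ be a finitely generated graded module. If $\mathcal M/[\mathfrak l,\mathfrak l]\mathcal M$ is finite-dimensional, then so is $\mathcal M$.

We use induction on $\dim\mathfrak l$, the abelian case being trivial. Choose a nonzero homogeneous central element $Z\in[\mathfrak l,\mathfrak l]$. By induction, $\mathcal M/Z\mathcal M$ is finite-dimensional. By the graded Nakayama lemma, $\mathcal M$ is finitely generated over $\mathbb C[Z]$.

On the finite-dimensional module $\mathcal M/(Z-1)\mathcal M$, the element $Z$ acts as the identity. It also has trace zero, being a sum of commutators. So this module is zero. Thus $\mathcal M$ has rank zero over $\mathbb C[Z]$ and is finite-dimensional. ∎

### Proof of Theorem B

Start with $f=f_0$. Suppose that $f$ is straight modulo $\mathfrak m=\gamma_j\mathfrak n$, where $1\le j\le k$. We straighten it modulo $\mathfrak m'=\gamma_{j+1}\mathfrak n$. After $k$ steps, Lemma 2.3 proves the theorem.

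Take the data of Section 3.

- If $j\ge2$, the $V_1$-component of $\varphi_n|_{\mathfrak f_1}$ is a fixed map $L$. It is a slope, so it is invertible.
- If $j=1$, then $\omega$ is bounded, and (L) shows that $b_\infty$ is affine with an invertible differential $L$. So (d) applies. In particular $\varphi_n$ and $e$ are bounded, $E=o(r)$, and the $V_1$-component of $\varphi_n|_{\mathfrak f_1}$ tends to $L$.

For $j\le i\le s$, put
$$U_n^i=\frac{v_i\circ\delta_r}{Er^{\,i-j}}.$$
By (b), $U_n^j\to U$. We show by induction on $i$ that $U^i_n$ subconverges locally uniformly, and that the limits satisfy (5.1).

Let $i>j$ and $X\in\mathfrak f_1$. Take the $V_i$-component of (3.3), divide by $Er^{i-j-1}$, and compose with $\delta_r$. The first term becomes $XU_n^i$. On compact sets, the other terms behave as follows.

1. The bracket $[\varphi_nX,v]$ contributes $[LX,U_n^{i-1}]_0+o(1)$, because the components $v_q$ with $q\le i-2$ contribute $O(r^{\varepsilon-1})$.

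2. The term $e(X)$ contributes $O(r^{\varepsilon-\theta})$.

3. Every remaining term is an iterated bracket of $l\ge1$ components $v_{q_1},\dots,v_{q_l}$ and one component $e_p(X)$. All indices are at least $j$, and $q_1+\dots+q_l+p\le i$. By the inductive hypothesis, such a term contributes
$$O\big(|e|\,(E/r^j)^{l-1}\,r^{\,q_1+\dots+q_l+1-i}\big),\qquad\text{where } q_1+\dots+q_l+1-i\le1-p.$$

If $j\ge2$, the terms of the third kind tend to zero, since $p\ge2$, $|e|=O(r^\varepsilon)$ and $E=O(r^{1+\varepsilon})$.

If $j=1$, then $e$ is bounded and $E=o(r)$. So these terms tend to zero unless $l=p=1$ and $q_1=i-1$. The exceptional term is
$$\tfrac12\,[U_n^{i-1},\,e_1(X)\circ\delta_r]_0.$$
It is locally bounded, and it tends weakly to zero by (d).

Thus the horizontal derivatives of $U_n^i$ are locally uniformly bounded, and $U^i_n(1)=0$. A subsequence converges locally uniformly, and the limit satisfies (5.1). This completes the induction.

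By Lemma 5.1, $U$ is a polynomial. This contradicts Lemma 3.1 and proves Theorem B. ∎

## 6. Lattices and examples

### Proof of Corollary C

Let $H$ be the Mal'cev completion of $\Lambda$. Lattices in nilpotent Lie groups are cocompact, so (1) follows from Theorems A and B.

Let $\Lambda\to\Gamma$ be an $m$-to-one quasi-isometry, with $m\ge1$. Extend it to a quasi-isometry $H\to N$. Normalize Haar measures so that both lattices have covolume $1$. These measures induce Haar measures $\mu_H,\mu_N$ on the graded groups, which are the limits of the rescaled counting measures of the lattices.

The map pushes counting measure to $m$ times counting measure. So every blow-down pushes $\mu_H$ to $m\mu_N$, and by rescaling again, so does each of its differentials. (This observation is also used in [Bu].) By Lemma 2.3, $\operatorname{gr}\Phi$ is such a differential. Since $\Phi$ and $\operatorname{gr}\Phi$ have the same Jacobian,
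$$\operatorname{covol}\Phi(\Lambda)=\tfrac1m\operatorname{covol}\Gamma.\tag{6.1}$$

The case $m=1$ gives one direction of (2). Conversely, uniform lattices of equal covolume in the same compactly generated locally compact group are bi-Lipschitz equivalent [GT].

For (3), suppose that $\Gamma$ has an $m$-to-one self quasi-isometry. By (6.1), $\mathfrak n$ has an automorphism of determinant $\pm1/m$. The group $\operatorname{Aut}\mathfrak n$ has finitely many components, so some derivation has nonzero trace.

Conversely, such a derivation gives automorphisms of every positive determinant. Since $\Gamma$ maps onto $\mathbb Z$, it has a subgroup $\Gamma'$ of index $m$. By (2) there is a bi-Lipschitz bijection $g:\Gamma'\to\Gamma$. Write $\Gamma=\bigsqcup_i\Gamma'c_i$. As in [D1], the map $xc_i\mapsto g(x)$ is an $m$-to-one self quasi-isometry. ∎

### Example 6.1: unitriangular groups

Let $N=UT_d(\mathbb R)$ with $d\ge4$, and let $k=\lceil d/2\rceil-1$. Then $\gamma_{k+1}N$ is abelian and $k\le d-3$.

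For an elementary matrix in $V_j$, the map $\operatorname{ad}$ has rank $d-j-1$. Every line in $V_j\otimes\mathbb C$ degenerates under the diagonal torus to the line of an elementary matrix. So (R) holds, by semicontinuity of rank. Condition (L) holds by [KMX2, CO].

Combining Theorem B with Gromov's polynomial growth theorem gives the following.

*Every finitely generated group quasi-isometric to $UT_d(\mathbb Z)$ is virtually a lattice in $UT_d(\mathbb R)$.*

### Example 6.2: a generic first relation

Let $\mathfrak l$ be the free real Lie algebra on $d\ge2$ generators, and let $m\ge5$. For $w$ in a nonempty Zariski-open subset of its degree-$m$ part, the following holds.

*Theorem B applies to every nilpotent quotient $\mathfrak l/\mathfrak r$ of class at most $2m-3$ such that $\mathfrak r+\gamma_{m+1}\mathfrak l=\mathbb Rw+\gamma_{m+1}\mathfrak l$.*

The higher-order terms of the first relation, and all later relations, are arbitrary.

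To prove this, take $k=m-2$. Then $\gamma_{k+1}$ is abelian, and the graded algebra is free through degree $m-1$. Commuting elements of a free Lie algebra are proportional. So for $2\le j\le k$, the map $\operatorname{ad}a$ is injective on $V_1\otimes\mathbb C$. For $j=1$, it is nonzero on each of the first two layers. This gives (R).

The degree-$m$ part of the free metabelian Lie algebra is an irreducible $SL_d$-module of dimension
$$(m-1)\binom{m+d-2}{m}>d^2-1.$$
In an irreducible module whose dimension exceeds that of the simple group, a generic vector has finite stabilizer [AVE]. Such a module has a nonconstant homogeneous invariant, so a generic line has finite stabilizer too.

Graded automorphisms preserve $\mathbb Rw$. For generic $w$ they therefore form a finite group modulo scalars, and so act conformally on $V_1$ for some inner product. Condition (L) follows from [CC, CO].

### Example 6.3: the same cone and the same cohomology ring

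Let $\mathfrak n_t$ have basis $X_1,\dots,X_6$ and nonzero brackets
$$[X_1,X_i]=X_{i+1}\ \ (i=2,3,4),\qquad[X_2,X_5]=[X_4,X_3]=X_6,\qquad[X_2,X_3]=tX_5.$$
The algebra $\mathfrak n_0$ is the nilradical of a Borel subalgebra of split $G_2$. We have $\operatorname{gr}\mathfrak n_t=\mathfrak n_0$, and $\mathfrak n_t\cong\mathfrak n_1$ for $t\ne0$. The algebras $\mathfrak n_0$ and $\mathfrak n_1$ are not isomorphic, because the characteristic ideal $\{X:[X,\gamma_2]\subset\gamma_4\}$ is abelian modulo $\gamma_5$ only when $t=0$.

*The cohomology rings agree.* Grade $\mathfrak n_t$ by giving the basis the weights $1,2,3,4,5,7$. By Kostant's theorem, $H^*(\mathfrak n_0)$ has a basis with the following weights.

| degree | 0 | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|---|
| weights | 0 | 1, 2 | 5, 6 | 10, 12 | 16, 17 | 20, 21 | 22 |

These weights are distinct. Semicontinuity and the Euler characteristic in each weight therefore give the same table for $\mathfrak n_1$. The weights force every product of positive-degree classes to vanish below degree $6$. So both rings are determined by Poincaré duality, and they are isomorphic.

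*Condition (R) holds with $k=2$.* The ideal $\gamma_3$ is abelian. In $\mathfrak n_0$, the image of $\operatorname{ad}X_3$ contains $X_4$ and $X_6$. For $(\alpha,\beta)\ne(0,0)$, the image of $\operatorname{ad}(\alpha X_1+\beta X_2)$ contains $X_3$, $\alpha X_4$ and $\beta X_6$.

*Condition (L) holds.* Graded automorphisms preserve $\mathbb RX_1$ and $\mathbb RX_2$, which are the centralizers in $V_1$ of $V_4$ and of $V_2$. So the abelianized components $p,q$ of a bi-Lipschitz self-map satisfy $X_2p=0$ and $X_1q=0$.

The left-invariant fields that kill a Lipschitz function $u$ form an ideal. Indeed, suppose that $Xu=0$ and that $Y$ is horizontal. Then $X^l(Yu)=((\operatorname{ad}X)^lY)u$, which vanishes for large $l$. The bounded function $Yu$ is thus polynomial along the flow of $X$, hence constant along it. So $[X,Y]u=0$.

It follows that $p=p(x_1)$ and $q=q(x_2)$, where $x_1,x_2$ are the abelian coordinates. In suitable coordinates on the Heisenberg quotient, the third component $z$ of the map satisfies $X_1z=0$ and $X_2z=p(x_1)q'(x_2)$. Hence, as distributions,
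$$0=((\operatorname{ad}X_1)^4X_2)z=p^{(4)}(x_1)\,q'(x_2).$$
Since $q'\neq0$, the function $p$ is a Lipschitz polynomial, so it is affine. The same argument applied to $pq-z$ shows that $q$ is affine. The horizontal differential is therefore constant, which proves (L).

By Theorem B, *the groups with Lie algebras $\mathfrak n_0$ and $\mathfrak n_1$ are not quasi-isometric, although they have the same asymptotic cone and the same real cohomology ring.* Both contain lattices.
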